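\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hy}{\widehat{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem*{Theorem*}{Theorem}
\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}
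\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}
\newtheorem{example}[dummy]{Example}
\newtheorem{assumption}[dummy]{Assumption}

\begin{document}
\title[The equivariant Gamma conjecture II]{The equivariant Gamma conjecture II for torus actions with isolated fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective variety with a torus action that has finitely many fixed points. We prove that Givental's $R$-matrix of the equivariant quantum cohomology of $X$ is Borel summable, and that its Borel sums are the Gamma-class flat sections of stable envelopes. The twists of these objects by characters form a full exceptional collection of the equivariant derived category, and their Gram matrix is the Stokes matrix. We assume nothing about $c_1(X)$ or the one-dimensional orbits, and use no mirror.
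\end{abstract}
\maketitle

\section{Introduction}

Let a torus $T$ act on a smooth projective variety $X$ with finitely many fixed points, and fix a value $\lambda\in\mathrm{Lie}(T)$ of the equivariant parameters. The equivariant quantum connection
\[
\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star
\]
has two natural families of flat sections. An equivariant sheaf $V$ gives a section $\cZ(V)$ through the Gamma class. A fixed point $p$ gives a formal section
\begin{equation}\label{eqn:intro}
e^{-u_p/z}\,\hy_p,\qquad \hy_p=y_{p,0}+y_{p,1}z+y_{p,2}z^2+\cdots,
\end{equation}
where $u_p$ is a canonical coordinate. The series $\hy_p$ diverge. We determine the complexes of sheaves that sum them.

\subsection{Motivation}

\subsubsection{Central charges and the Gamma conjecture}
The sections $\cZ(V)$ come from the integral structure of \cite{Ir09,KKP}; see \cite{CIJ} for the equivariant form. The pairing $(\one,\cZ(V))$ is the central charge of $V$. For semi-positive toric orbifolds, Fang \cite{Fa} identifies the equivariant central charge with an oscillatory integral over the T-dual brane, and suggests that this should bear on the Gamma conjecture II.

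That conjecture \cite{GGI} refines one of Dubrovin \cite{Du}. It predicts that the asymptotically exponential flat sections of a semisimple quantum connection come from a full exceptional collection, whose Gram matrix is the Stokes matrix. Known cases include Grassmannians \cite{GGI}, toric Fano manifolds \cite{FZ} and del Pezzo surfaces \cite{HKLS}.

An equivariant version for the Borel sums of \eqref{eqn:intro} was proposed by Fuji--Iwaki--Manabe--Satake \cite{FIMS}, who identify a Stokes multiplier of $\bP^1$ with an equivariant Euler pairing. Tarasov--Varchenko \cite{TV} and Cotti--Varchenko \cite{CV} treat projective spaces in a different limit, where $\lambda/z$ is fixed and the Novikov variable tends to infinity. These works use explicit differential equations. For a general torus action no such equation is available.

\subsubsection{Givental's $R$-matrix}
Up to the sign of $z$, the $\hy_p$ are the columns of the matrix $\Psi R$ from which Givental \cite{Gi01} recovers the higher genus equivariant invariants. In the non-equivariant theory $R$ solves a differential equation in $z$, and its summability follows from the theory of irregular singularities. At fixed $\lambda\ne0$ that equation is lost. Mirror symmetry suggests infinitely many Borel singularities, as for exponential integrals of closed $1$-forms \cite{KS}. So summability is itself part of the problem.

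\subsubsection{Stable envelopes}
Stable envelopes \cite{MO,Ok17} are classes supported on attracting sets whose weights at the fixed points lie in prescribed windows. Their realization through the window categories of \cite{HL} is an idea of Halpern-Leistner, Maulik and Okounkov; compare \cite{Ok21}. Section \ref{sec:torus} is a version of this construction. Window conditions also control the growth of Gamma function integrands in gauged linear sigma models \cite{HR}, and elliptic stable envelopes remove the poles of vertex functions of Nakajima varieties \cite{AO}. Our argument is guided by both phenomena.

\subsection{Main theorem}
Let $M$ be the character lattice of $T$. We call a direction $\theta\in\bR$ \emph{admissible} if $\Re(e^{-\ii\theta}a(\lambda))\neq0$ for all tangent weights $a$ at the fixed points, and
\[
\Im\big(e^{-\ii\theta}(u_p-u_r+2\pi\ii\,m(\lambda))\big)\ne0\qquad(p\ne r,\ m\in M).
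\]
At a very general point of the quantum cohomology this excludes only countably many directions.

\begin{Theorem*}
Let $X$ be a smooth projective variety on which $T$ acts with finitely many fixed points, and let $\lambda$ satisfy Assumption \ref{ass:regular}.
\begin{enumerate}
\item Near the large radius limit, the big equivariant quantum product converges, and every $\cZ(V)$ is holomorphic on the universal cover of $\{z\ne0\}$.
\item There, each $\hy_p$ is Borel summable in every admissible direction $\theta$. Its sum is $e^{u_p/z}\cZ(\Delta_p)$, where $\Delta_p\in D^b_T(X)$ is the stable envelope for the real cocharacter $\Re(e^{-\ii\theta}\lambda)$ and the slope $\frac1{2\pi}\Im(e^{-\ii\theta}u)$.
\item The objects $\Delta_p\otimes m$, ordered by $\Im(e^{-\ii\theta}(u_p+2\pi\ii\,m(\lambda)))$, form a full exceptional collection of $D^b_T(X)$. The Stokes matrix between $\theta$ and $\theta+\pi$ is the Gram matrix $\chi_T(\Delta_p,\Delta_r)$.
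\item Let $T=\bC^*$. Continue the quantum product analytically along a path of semisimple points on which $u_p-u_r\notin2\pi\ii\lambda\bZ$ for $p\ne r$. Then \textup{(2)} and \textup{(3)} hold at the end point for a mutation of the stable envelopes. Moreover $\hy_p$ is resurgent: its Borel transform continues along every path that avoids $\bigcup_r(u_r+2\pi\ii\lambda\bZ)$.
\end{enumerate}
\end{Theorem*}

\begin{remark}
The theorem applies to all $G/P$, to all smooth projective toric and spherical varieties, and to Hilbert schemes of points on smooth projective toric surfaces. Together with \cite{Fa}, it specifies which T-dual branes of a semi-positive toric manifold give Borel sums.
\end{remark}

\begin{remark}
Convergence was known when there are finitely many one-dimensional orbits \cite{Ir07}; see also the recent papers \cite{Mi,LLYZ}. In that case Givental's fixed point recursion \cite{Gi96} is available. We replace it by a recursion derived from equivariant K-theory.
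\end{remark}

\begin{remark}
We do not prove the non-equivariant Gamma conjecture II. Our collections are infinite, and their members need not stay exceptional when the action is forgotten.
\end{remark}

\subsection{Outline}
Section \ref{sec:torus} constructs the stable envelopes. In Section \ref{sec:connection} we show that the poles of the Gamma class cancel those of the descendant invariants. Section \ref{sec:convergence} turns this cancellation into a recursion and proves (1). Parts (2) and (3) are proved in Section \ref{sec:borel}, and part (4) in Section \ref{sec:continuation}.

\section{Varieties with a torus action}\label{sec:torus}

\subsection{Definition}
We work over $\bC$. Let $X$ be smooth, connected and projective of dimension $n$, with finite fixed set $F=X^T$. Put $\ft=\mathrm{Lie}(T)$, and let $A_p$ be the multiset of weights of $T_pX$. Fix a $T$-linearized ample line bundle $\cL$, with equivariant first Chern class $\omega$ and weight $\mu_p\in M$ at $p$.

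For $E$ in the equivariant bounded derived category $D^b_T(X)$, we write $E|_p$ for the derived fibre and $E\otimes m$ for the twist by $m\in M$. The weights of a complex are those of its cohomology. The complex $\RHom(E,E')$ carries a $T$-action. Its invariant part is $\RHom_T(E,E')$ and its character is $\chi_T(E,E')\in\bZ[M]$.

\begin{assumption}\label{ass:regular}
The numbers $a(\lambda)$, for $a\in\bigcup_pA_p$, are nonzero, and no ratio of two of them is real and irrational.
\end{assumption}

This holds on a dense open subset of $\ft$, and for every $\lambda\ne0$ if $T=\bC^*$. Put
\[
\Pi=\{k/a(\lambda):k\in\bZ\setminus\{0\},\ a\in\textstyle\bigcup_pA_p\}.
\]
The set $\Pi$ lies on finitely many lines through $0$, and on each line it lies in a cyclic group. We can therefore fix $\rho>0$ such that the discs of radius $3\rho$ about the points of $\Pi\cup\{0\}$ are disjoint.

\subsection{Attracting cells}
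Let $\xi\in\ft_\bR$ be nonzero on all tangent weights. Split $A_p=A_p^+\sqcup A_p^-$ by the sign of $a(\xi)$, and put
\[
n_p=\sum_{a\in A_p^-}a,\qquad \eta_p=-n_p(\xi).
\]
Choose an integral cocharacter $\xi'$ giving the same signs. The attracting cell $X_p$ of $p$ under $\xi'$ is equivariantly isomorphic to the representation with weights $A_p^+$ \cite{BB}. If $r\ne p$ is a fixed point in its closure, then
\begin{equation}\label{eqn:moment}
\mu_r(\xi')<\mu_p(\xi').
\end{equation}
To see this, restrict to $X_p$ a weight section of a power of $\cL$ that vanishes at $p$ but not at $r$.

Order $F$ by decreasing $\mu_p(\xi')$. Then $U_p=\bigcup_{r\le p}X_r$ is open and $X_p$ is closed in it. The structure sheaves of the cell closures form a $\bZ[M]$-basis of $K_T(X)$. By \eqref{eqn:moment}, the bases for $\xi$ and $-\xi$ pair by a triangular matrix with units on the diagonal. Hence $\chi_T$ is a perfect pairing.

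Write $\min E|_p$ and $\max E|_p$ for the extreme values of $m(\xi)$ over the weights $m$ of $E|_p$.

\begin{lemma}\label{lem:local}
Let $E,E'\in D^b_T(U_p)$ and $c=|A_p^-|$.
\begin{itemize}
\item[(a)] If $m(\xi)\le\min E|_p$, then $\RHom_T(E,\cO_{X_p}\otimes m)=(E|_p)_m^*$.
\item[(b)] If $m(\xi)\ge\max E|_p$, then $\RHom_T(\cO_{X_p}\otimes(m+n_p),E)=(E|_p)_m[-c]$.
\item[(c)] Every weight $m$ of $R\Gamma_{X_p}(U_p,E^\vee\otimes E')$ satisfies
\[
m(\xi)\le\max E'|_p-\min E|_p-\eta_p .
\]
The part attaining equality is the corresponding part of $E|_p^*\otimes E'|_p\otimes n_p[-c]$.
\end{itemize}
\end{lemma}
\begin{proof}
An equivariant perfect complex on $X_p$ has a minimal free model, generated by the cohomology of its fibre at $p$. All nonconstant monomials on $X_p$ have weights negative on $\xi$, and so does the normal bundle $\cN$. Now (a) and (b) follow by adjunction, as the right adjoint of push-forward is $E\mapsto E|_{X_p}\otimes\det\cN[-c]$. For (c), filter the local cohomology by order of pole. The graded pieces are
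\[
R\Gamma(X_p,E^\vee\otimes E'\otimes\mathrm{Sym}^j\cN\otimes\det\cN)[-c],\qquad j\ge0.\qedhere
\]
\end{proof}

\subsection{Stable envelopes}
A \emph{slope} is a vector $s\in\bR^F$ with $s_p-s_r\notin M(\xi)$ for $p\ne r$.

\begin{definition}\label{def:periodic}
A family $(E_p)_{p\in F}$ is a \emph{periodic exceptional collection} for $(\xi,s)$ if the $E_p\otimes m$ generate $D^b_T(X)$ as a triangulated category, and every weight $m$ of $\RHom(E_p,E_r)$ satisfies
\[
m(\xi)<s_r-s_p,
\]
except on the line spanned by the identity when $p=r$.
\end{definition}

The $E_p\otimes m$, ordered by $s_p+m(\xi)$, then form a full exceptional collection, in which tied objects are orthogonal. The classes $[E_p]$ form a basis of $K_T(X)$.

\begin{proposition}\label{prop:envelope}
There is a periodic exceptional collection $(\Delta_p)$ for $(\xi,s)$ such that $\Delta_p|_{U_p}=\cO_{X_p}$ and, for $r\ne p$, every weight $m$ of $\Delta_p|_r$ satisfies
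\begin{equation}\label{eqn:window}
0<m(\xi)-s_p+s_r<\eta_r .
\end{equation}
\end{proposition}

We call $\Delta_p$ the \emph{stable envelope} of $p$. It may depend on $\xi$ itself, and not only on its chamber.

\begin{proof}
Start with $\cO_{X_p}$ on $U_p$ and add one cell $X_r$ at a time. Let $E$ be any extension to $U_r$ of the object built so far. By Lemma \ref{lem:local}(a), $\cO_{X_r}$ is exceptional in $D^b_T(U_r)$. Put $\delta=\min_a|a(\xi)|$.

Suppose a lowest weight $m$ of $E|_r$ has $m(\xi)<s_p-s_r$. Replace $E$ by the fibre of the universal map from $E$ to shifts of $\cO_{X_r}\otimes m$. By (a) this removes the weight $m$. The new weights have values in $[m(\xi)+\delta,m(\xi)+\eta_r]$. After finitely many steps the lower bound in \eqref{eqn:window} holds.

Suppose next that a highest weight $m$ violates the upper bound. Take the cone of the evaluation map from shifts of $\cO_{X_r}\otimes(m+n_r)$. By (b) this removes $m$, and the new weights have values in $[m(\xi)-\eta_r,m(\xi)-\delta]$. This process keeps the lower bound and also terminates. Equality in \eqref{eqn:window} cannot occur because $s$ is a slope.

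The complex $\RHom(\Delta_p,\Delta_{p'})$ has a finite filtration whose pieces are the local cohomologies along the cells $X_r$. By (c), each piece has weights with $m(\xi)\le s_{p'}-s_p$. Equality requires $r=p=p'$, and then holds on a single line, which accounts for the identity.

Finally, equivariant sheaves on $X_p$ have finite resolutions by sums of the $\cO_{X_p}\otimes m$. So these objects generate the complexes on $U_p$ supported on $X_p$. Fullness follows by localization and descending induction on $p$.
\end{proof}

\section{The equivariant quantum connection}\label{sec:connection}

\subsection{Flat sections and the Gamma class}
Put $w=1/z$. In analytic formulas a character stands for its value at $\lambda$. Let $H$ be the specialization of $H^*_T(X;\bC)$ at $\lambda$. It has a basis of idempotents $\phi_p$ with $(\phi_p,\phi_r)=\delta_{pr}/e_p$, where $e_p=\prod_{a\in A_p}a$. For a formal variable $q$ and a formal point $\tau=\sum\tau_p\phi_p$, set
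\[
\lla\gamma_1,\dots,\gamma_k\rra=\sum_{d,j}\frac{q^{\omega\cdot d}}{j!}\langle\gamma_1,\dots,\gamma_k,\tau,\dots,\tau\rangle^X_{0,k+j,d}.
\]
The quantum product and the fundamental solution are defined by
\[
(\alpha\star\beta,\gamma)=\lla\alpha,\beta,\gamma\rra,\qquad
(\alpha,L\beta)=(\alpha,\beta)-\Big\langle\!\!\Big\langle\alpha,\frac{\beta}{z+\psi}\Big\rangle\!\!\Big\rangle .
\]
We use the following standard identities \cite{Gi96,Ir09}:
\begin{gather}
z\partial_\alpha L+\alpha\star L=0,\qquad zq\partial_qL+\omega\star L=L\omega,\qquad L|_{q=0}=e^{-\tau w},\label{eqn:qde}\\
(L(-z)\alpha,L(z)\beta)=(\alpha,\beta),\qquad L=1+O(w),\qquad L\one=\one-\tau w+O(w^2).\label{eqn:unitary}
\end{gather}

We evaluate elements of $\bZ[M]$ by $m\mapsto t^m:=e^{-2\pi\ii mw}$. For $V\in K_T(X)$ and $q=e^\ell$, define
\[
\kappa(V)=\sum_pV|_p(t)\prod_{a\in A_p}z^{aw}\Gamma(1+aw)\;\phi_p,\qquad
\cZ(V)=\Big(\frac z{2\pi}\Big)^{n/2}L\,e^{-\ell\omega w}\kappa(V).
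\]
Up to a power of $z$, $\kappa$ is the class used in \cite{Fa}. By the divisor equation, $\cZ(V)$ depends on $(\tau,\ell)$ only through $\tau+\ell\omega\in H$. Equation \eqref{eqn:unitary}, the reflection formula for $\Gamma$ and the fixed point formula give
\begin{equation}\label{eqn:pairing}
\big(\cZ(V)(e^{\pi\ii}z),\cZ(V')(z)\big)=\sum_p\frac{(V^\vee\otimes V')|_p(t)}{\prod_{a\in A_p}(1-t^{-a})}=\chi_T(V,V')(t).
\end{equation}

\subsection{Formal solutions}
In this section a \emph{coefficient} means a coefficient of a series in $q$ and $\tau$. The next lemma is essentially due to Givental \cite{Gi01}.

\begin{lemma}\label{lem:factor}
There is a factorization $L=\Psi P\,e^{-vw}$ with the following properties. The matrices $\Psi=1+O(q)$ and $v=\mathrm{diag}(v_p)$, with $v_p=\tau_p+O(q)$, have entries in $\bC[[q,\tau]]$. The coefficients of $P=1+O(q)$ are rational in $w$ with poles in $\Pi$, and $P|_{w=\infty}=1$.
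\end{lemma}
\begin{proof}
On a $T$-fixed component of a moduli space of stable maps, $\psi$ is a nilpotent class plus a weight. The weight is $0$ if the marked point lies on a contracted component. Otherwise it is $-a/k$, with $a$ a tangent weight and $k\ge1$. So there is a product $D(z)$ of factors $z$ and $z-a/k$ such that $D(-\psi)$ vanishes on the fixed locus. By virtual localization \cite{GP}, $D(z)$ times the corresponding coefficient of $L$ is a polynomial in $z$. Thus the coefficients of $L$ are rational in $w$, with poles in $\Pi\cup\{\infty\}$.

The product $\star$ is semisimple over $\bC[[q,\tau]]$. The usual formal diagonalization \cite[\S1]{Gi01} gives a gauge transformation $G=1+O(q)$ over $\bC[[q,\tau,z]]$ that makes all $z\partial_\alpha+\alpha\star$ diagonal. Their leading terms separate the fixed points, so the commuting operator $zq\partial_q+\omega\star$ also becomes diagonal.

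By flatness, the $p$-th diagonal entry of the connection is $zd+d(\tau_p+\mu_p\log q+f_p)$ with $f_p\in q\,\bC[[q,\tau,z]]$. Put $v_p=\tau_p+f_p|_{z=0}$ and absorb the rest of $f_p$ into $G$. By \eqref{eqn:qde}, the matrix $C=e^{vw}G^{-1}L$ is independent of $\tau$ and satisfies
\[
zq\partial_qC+[\omega,C]=0,\qquad C|_{q=0}=1.
\]
Its coefficients lie in $\bC((z))$, so $C=1$. Take $\Psi=G|_{z=0}$ and $P=\Psi^{-1}G$.
\end{proof}

Given a direction $\theta$, choose $\log a$ with imaginary part in $(\theta-\frac\pi2,\theta+\frac{3\pi}2)$ for each tangent weight, and use it to define $\sqrt a$. The formal solutions \eqref{eqn:intro} are
\begin{align}
u_p&=v_p+\ell\mu_p-\sum_{a\in A_p}(a\log a-a),\label{eqn:u}\\
\hy_p&=\Psi\widehat P\phi_p\prod_{a\in A_p}\sqrt a\,\exp\Big(\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac za\Big)^{2k-1}\Big).\label{eqn:y}
\end{align}
Here $\widehat P$ is the coefficientwise expansion of $P$ at $z=0$, and the $B_{2k}$ are Bernoulli numbers. The last factor is Givental's normalization of $R$ at $q=0$. Another choice of logarithms multiplies $e^{-u_p/z}\hy_p$ by some $\pm t^m$.

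\subsection{Cancellation of poles}
Fix $w_0\in\Pi$. Let $M_0=\{m\in M:m(\lambda)w_0\in\bQ\}$, and choose $\zeta\in\ft_\bQ$ with $m(\zeta)=m(\lambda)w_0$ for all $m\in M_0$. Put $\nu=\lambda w-\zeta$. Then
\begin{equation}\label{eqn:nonresonant}
\text{for every }m\in M\otimes\bQ,\text{ the value of }m(\nu)\text{ at }w_0\text{ is zero or not rational.}
\end{equation}

\begin{proposition}\label{prop:poles}
For $V\in K_T(X)$ and $c\in\bC$, every coefficient of
\[
\sum_pq^{-\mu_p(\zeta)}\,e^{-c\mu_p(\nu)}\,\kappa(V)|_p\;L\phi_p
\]
is holomorphic at $w_0$.
\end{proposition}

The proof adapts the localization computation for shift operators \cite{MO}, \cite[Theorem 3.14]{Ir17} to the rational cocharacter $\zeta$. Fibrations over an orbifold sphere appear in this role in \cite{TW}.

\begin{proof}
\emph{Step 1: a fibration.} Write $\zeta=k/N$ with $k:\bC^*\to T$ and $N\ge2$. Let
\[
\cE=[X\times(\bC^2\setminus0)/\bC^*],\qquad h\cdot(x,x_0,x_1)=(k(h)^{-1}x,\,hx_0,\,h^Nx_1).
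\]
This smooth projective Deligne--Mumford stack fibres over $\bP(1,N)$. Let $T$ act on $X$, and let a further $\bC^*$ with parameter $z$ scale $x_1$ with weight $-1$.

The fibre over $0=[1:0]$ is $\iota:X\hookrightarrow\cE$, with normal weight $-z$. The fibre over $\infty$ is $[X/\boldsymbol\mu_N]$, on which the equivariant parameter is $\lambda'=\lambda-\zeta z=z\nu$. Each $p\in F$ gives a section $\sigma_p$. The stacky points of these sections lie in the twisted sector supported on $X^g$, where $g=k(e^{2\pi\ii/N})$.

Let $\alpha\in H^*_T(X)$, and let $\beta\in H^*_T(X^g)$ be a class on this sector, with parameter $\lambda'$. Put $\hat\tau=-\iota_*\tau/z$. Using genus zero twisted stable maps \cite{AGV}, define
\[
\mathsf S(\alpha,\beta)=\sum_{d,j}\frac{q^{\deg d}}{j!}\langle\iota_*\alpha,\hat\tau,\dots,\hat\tau,\beta\rangle^{\cE}_{0,j+2,d}.
\]
Here $d$ runs over the classes that project to $[\bP(1,N)]$, and the degree is taken with the line bundle induced by $\cL$. The moduli spaces are proper, so each coefficient of $\mathsf S$ is a polynomial in $\lambda$ and $z^{\pm1}$.

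\emph{Step 2: localization.} A fixed map has one horizontal component. By representability it maps isomorphically to $\bP(1,N)$. As $T$ acts trivially on the base, it is one of the $\sigma_p$. The other components form trees over $0$ and $\infty$. Since $\iota_*\alpha$ and $\hat\tau$ vanish over $\infty$, only maps with all untwisted markings over $0$ contribute. The contribution has three factors.

The section $\sigma_p$ has degree $-\mu_p(\zeta)$ and normal bundle $\cN_p=\bigoplus_{a\in A_p}\cO(-a(k))$. Put $j_a=\lfloor-a(\zeta)\rfloor+1$. The summand for $a$ has $H^0$ with weights $a+jz$ for $0\le j<j_a$, and $H^1$ with weights $a+jz$ for $j_a\le j<0$. So the section contributes $q^{-\mu_p(\zeta)}/\mathsf e_p$, where
\begin{equation}\label{eqn:edge}
\mathsf e_p=\prod_{a\in A_p}z^{j_a}\frac{\Gamma(aw+j_a)}{\Gamma(aw)}.
\end{equation}

Over $0$, moving the special point along the section has weight $-z$. This cancels the factor in $\iota^*\iota_*\alpha=-z\alpha$. If a tree is attached, its deformation in the base direction cancels the gluing condition in that direction. Gluing along $X$ gives $e_p$, and smoothing the node gives $1/(-z-\psi)$. The total is $e_p(\alpha,L\phi_p)$.

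Over $\infty$, the map without a tree contributes $c_0\,\beta|_p$, where $c_0\ne0$ is a constant independent of $p$. A tree is a map of positive degree $d$ to $[X/\boldsymbol\mu_N]$ with two twisted markings of opposite monodromy. The normal bundle of the fibre pulls back to a nontrivial flat line bundle of Euler characteristic zero, so it has no cohomology. Summing over the fixed loci of such trees gives $(K_d\beta)|_p$, where up to a constant
\[
K_d\beta=\ev_{1*}\Big(\frac{\ev_2^*\beta}{z-\psi_1}\Big)
\]
and the push-forward is taken against the virtual class. As in Lemma \ref{lem:factor}, the matrix of $K_d$ in a $\bC[\lambda']$-basis of $H^*_T(X^g)$ is rational. Its denominators are products of terms $z+m(\lambda')=z(1+m(\nu))$ with $m\in M\otimes\bQ$.

With $K=c_0+\sum_{d>0}q^dK_d$ we obtain
\begin{equation}\label{eqn:shift}
\mathsf S(\alpha,\beta)=\sum_pq^{-\mu_p(\zeta)}\,\frac{e_p}{\mathsf e_p}\,(\alpha,L\phi_p)\,(K\beta)|_p .
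\end{equation}
Now specialize $\lambda$. Let $\cO_0$ be the ring of holomorphic germs at $w_0$, and let $\cA=H^*_T(X^g)\otimes_{\bC[\lambda']}\cO_0$. By \eqref{eqn:nonresonant}, $K$ is an automorphism of $\cA[[q^{1/N}]]$. Hence the right side of \eqref{eqn:shift} has holomorphic coefficients when $K\beta$ is replaced by any element of $\cA$.

\emph{Step 3: the Gamma class.} Put $f_a=a(\zeta)+j_a\in(0,1]$. By \eqref{eqn:edge},
\[
e^{-c\mu_p(\nu)}\kappa(V)|_p=\frac{e_p}{\mathsf e_p}\,b_p,\qquad
b_p=e^{-c\mu_p(\nu)}\,V|_p(t)\prod_{a\in A_p}z^{a(\nu)+f_a-1}\Gamma(a(\nu)+f_a).
\]
It remains to find an element of $\cA$ that restricts to $b_p$ at each $p$.

The numbers $f_a$, and the first factor in $t^m=e^{-2\pi\ii m(\zeta)}e^{-2\pi\ii m(\nu)}$, depend only on the eigenvalue of $g$. So $b_p$ is built from expressions $\sum f(m(\nu))$ and $\prod f(m(\nu))$, where $m$ runs over the weights at $p$ of a $g$-eigenbundle of $\cL$, $V$ or $TX$ on $X^g$. By \eqref{eqn:nonresonant}, each $f$ is holomorphic at the relevant arguments, and nonzero in the case of a product.

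Let $x_i$ be the equivariant Chern roots of such an eigenbundle, and put $Q(x)=\prod(x-wx_i)\in\cA[x]$. Every maximal ideal of $\cA$ comes from a fixed point. So $Q(x)$ is invertible unless $x$ is one of the values $m(\nu)|_{w_0}$. Integrating over small circles about these values gives
\[
\frac1{2\pi\ii}\oint f(x)\frac{Q'(x)}{Q(x)}\,dx\in\cA,
\]
which restricts to $\sum f(m(\nu))$. For a product, apply this to $\log f$ and exponentiate.
\end{proof}

\section{Recursion and convergence}\label{sec:convergence}

\subsection{The recursion}
Keep $w_0$, $M_0$ and $\zeta$ as above. Let $T_0\subset T$ be the subtorus on which $M_0$ is trivial. Let $Y_p$ be the closure of the $\zeta$-attracting cell of $p$ in $X^{T_0}$. By Assumption \ref{ass:regular}, $Y_p$ depends only on the ray $\bR_{>0}w_0$, so only finitely many such varieties occur.

If $r\ne p$ is a fixed point of $Y_p$, then $\mu_p-\mu_r\in M_0$. By \eqref{eqn:moment},
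\begin{equation}\label{eqn:gain}
d_{pr}(w_0):=(\mu_p-\mu_r)(\zeta)=(\mu_p-\mu_r)(\lambda)\,w_0\ \ge\ c_1|w_0|
\end{equation}
for a constant $c_1>0$. Set $J^{w_0}_{pr}=\kappa(\cO_{Y_p})|_r\big/\kappa(\cO_{Y_p})|_p$.

Use $(q,v)$ as coordinates in place of $(q,\tau)$, and write $P=\sum_dq^dP_d(v,w)$. Let $\pp_{w_0}$ denote the principal part at $w_0$.

\begin{proposition}\label{prop:recursion}
We have $P_0=1$ and, for $d\ge1$,
\[
P_d\phi_p=-\sum_{w_0,\,r}\pp_{w_0}\Big(e^{(v_p-v_r)w}\,J^{w_0}_{pr}\,P_{d-d_{pr}(w_0)}\phi_r\Big).
\]
The sum runs over the finitely many pairs as above with $d_{pr}(w_0)\in\{1,\dots,d\}$. In particular, $P_d$ is entire in $v$, and its poles satisfy $c_1|w_0|\le d$.
\end{proposition}
\begin{proof}
The fibre $\cO_{Y_p}|_p$ has character $\prod(1-t^{-a})$, over the weights normal to $Y_p$. If $aw_0$ is a positive integer, then $a$ is tangent to $Y_p$. If it is a negative integer, then $a$ is normal, and the zero of $1-t^{-a}$ cancels the pole of $\Gamma(1+aw)$. So $\kappa(\cO_{Y_p})|_p$ is a unit at $w_0$.

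Apply Proposition \ref{prop:poles} with $V=\cO_{Y_p}$ and $c=0$. Divide by this unit and multiply by $q^{\mu_p(\zeta)}e^{v_pw}\Psi^{-1}$. We find that
\[
P\phi_p+\sum_rq^{d_{pr}(w_0)}e^{(v_p-v_r)w}J_{pr}^{w_0}\,P\phi_r
\]
is holomorphic at $w_0$. For $d\ge1$, the Taylor coefficients of $P_d$ in $v$ are rational functions vanishing at infinity. Each is therefore the sum of its principal parts.
\end{proof}

\subsection{Estimates}
A function $f$ on a closed sector has the \emph{Gevrey expansion} $\sum y_kz^k$ if, for $z$ in a fixed neighbourhood of $0$ and all $j\ge0$,
\begin{equation}\label{eqn:gevrey}
\Big|f(z)-\sum_{k<j}y_kz^k\Big|\le C^{j+1}j!\,|z|^j .
\end{equation}
Such expansions can be multiplied, and a function that is $O(e^{-c|w|})$ has expansion zero. Let $\Omega$ be the set of points at distance at least $2\rho$ from $\Pi$.

\begin{theorem}\label{thm:convergence}
For each $R>0$ there is $\epsilon>0$ such that the following hold, locally uniformly, for $\max|\tau_p|<R$ and $|q|<\epsilon$.
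\begin{itemize}
\item[(a)] The series $\star$, $v$ and $\Psi$ converge, and so does $P$ for $w\in\Omega$.
\item[(b)] On any closed sector that meets no ray $\bR_{>0}w_0$ with $w_0\in\Pi$, the matrix $P$ has the Gevrey expansion $\widehat P$.
\item[(c)] Each $\cZ(V)$ extends holomorphically to the universal cover of $\{z\neq0\}$. It is $O(e^{C|w|})$ as $z\to0$ with bounded argument.
\end{itemize}
\end{theorem}
\begin{proof}
Suppose $w$ has bounded argument and distance at least $\rho$ from $\Pi\cup\{0\}$. Stirling's formula and the reflection formula give
\begin{equation}\label{eqn:type}
|z^{aw}\Gamma(1+aw)|^{\pm1}\le e^{C|w|},\qquad|1-t^{-a}|^{\pm1}\le e^{C|w|}.
\end{equation}
Hence $|e^{(v_p-v_r)w}J^{w_0}_{pr}|\le e^{C'|w_0|}$ on the circle $|w-w_0|=\rho$, for $v$ in a fixed bounded set.

Let $\|f\|_{w_0}$ be the root mean square of $f$ on this circle. Parseval's identity gives $\|\pp_{w_0}f\|_{w_0}\le\|f\|_{w_0}$. Cauchy's formula gives $|\pp_{w_0}f(w)|\le\|f\|_{w_0}$ for $|w-w_0|\ge2\rho$. Put $N_d=\sup_{p,w_0}\|P_d\phi_p\|_{w_0}$. The number of pairs $(w_0,r)$ with a given value of $d_{pr}(w_0)$ is bounded. So Proposition \ref{prop:recursion} and \eqref{eqn:gain} give a constant $A$ with
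\[
N_d\le\sum_{j=1}^dA^jN_{d-j},\qquad\text{and hence}\qquad N_d\le(2A)^d.
\]
For $|q|\le1/(4A)$ it follows that, on $\Omega$,
\begin{equation}\label{eqn:mittag}
P=1+\sum_{w_0\in\Pi}P^{w_0},\qquad P^{w_0}:=\sum_{d\ge c_1|w_0|}q^d\,\pp_{w_0}P_d=O(2^{-c_1|w_0|}).
\end{equation}
The bound on $P^{w_0}$ holds for all $|w-w_0|\ge2\rho$. In particular $P=1+O(q)$ uniformly on $\Omega$.

(a) By \eqref{eqn:unitary}, we have $\Psi=P|_{w=0}^{-1}$ and $\tau=v\one-\Psi\,\partial_wP|_{w=0}\one$. So $v\mapsto\tau$ is holomorphic, and differs from the identity by $O(q)$ on bounded sets. It can be inverted for small $q$. Then $L$ converges, and so does $\star$ by \eqref{eqn:qde}.

(b) Write $P^{w_0}$ as a Cauchy integral over $|x-w_0|=2\rho$, and expand
\[
\frac1{w-x}=\sum_{k<j}\frac{x^k}{w^{k+1}}+\frac{x^j}{w^j(w-x)}.
\]
For large $w$ in the sector, $|w-x|$ is at least a constant times $|w|$. Also
\[
\sum_{w_0}(|w_0|+2\rho)^j\,2^{-c_1|w_0|}\le C^{j+1}j!.
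\]
This proves \eqref{eqn:gevrey}. The estimate is uniform in $(q,\tau)$, so the expansion agrees coefficientwise with $\widehat P$.

(c) On the circle $|w-w_0|=2\rho$, the Taylor series of $L$ in $(q,\tau)$ converges uniformly. Proposition \ref{prop:poles} with $c=\ell$ and $q=e^\ell$ writes $\cZ(V)$ there as a uniformly convergent sum of functions holomorphic on the disc. So $\cZ(V)$ extends across the disc. The growth bound holds on $\Omega$ by \eqref{eqn:type} and \eqref{eqn:mittag}, and on the discs by the maximum principle.
\end{proof}

We write $\cU\subset H$ for the open set of points $\tau+\ell\omega$ covered by Theorem \ref{thm:convergence}.

\section{Borel sums and stable envelopes}\label{sec:borel}

We recall two classical facts \cite{Ba}. If $f$ has a Gevrey expansion on a sector of opening greater than $\pi$ bisected by $\arg z=\theta$, then the expansion is Borel summable in the direction $\theta$ and its sum is $f$ (Watson's theorem). Stirling's series is a Gevrey expansion on closed subsectors of $|\arg x|<\pi$.

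Fix a point of $\cU$ and an admissible $\theta$, and put
\begin{equation}\label{eqn:slope}
\xi=\Re(e^{-\ii\theta}\lambda),\qquad s_p=\frac1{2\pi}\Im(e^{-\ii\theta}u_p).
\end{equation}
Admissibility says exactly that $\xi$ is nonzero on the tangent weights and that $s$ is a slope. Let $(\Delta_p)$ be the stable envelopes for $(\xi,s)$.

\begin{theorem}\label{thm:main}
The function $e^{u_p/z}\cZ(\Delta_p)$ has the Gevrey expansion $\hy_p$ on a sector of opening greater than $\pi$ bisected by $\theta$. It is therefore the Borel sum of $\hy_p$ in the direction $\theta$. The estimates are locally uniform on $\cU$.
\end{theorem}
\begin{proof}
For $r\in F$ let
\[
G_r=\Big(\frac z{2\pi}\Big)^{n/2}\prod_{a\in A_r}e^{-w(a\log a-a)}z^{aw}\Gamma(1+aw)\prod_{a\in A_r^-}(1-t^{-a}).
\]
For $a=-b\in A_r^-$ we have $\log a=\log b+\pi\ii$ with $|\Im\log b-\theta|<\frac\pi2$, and
\[
z^{aw}\Gamma(1+aw)(1-t^{-a})=\frac{2\pi\ii\,e^{-\pi\ii bw}}{z^{bw}\,\Gamma(bw)}.
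\]
So for small $\varepsilon>0$, Stirling's formula applies to every factor on $|\arg z-\theta|\le\frac\pi2+\varepsilon$. It shows that the Gevrey expansion of $G_r$ is the product in \eqref{eqn:y}. By Lemma \ref{lem:factor} and \eqref{eqn:u},
\begin{equation}\label{eqn:sum}
f:=e^{u_pw}\cZ(\Delta_p)=\sum_r\frac{e^{(u_p-u_r)w}\,\Delta_p|_r(t)}{\prod_{a\in A_r^-}(1-t^{-a})}\;G_r\,\Psi P\phi_r .
\end{equation}
The fraction equals $1$ for $r=p$.

Consider the two rays $w=\pm\ii ye^{-\ii\theta}$, $y>0$, which bound the half-plane centred at $\theta$. On them
\[
\big|e^{(u_p-u_r)w}t^m\big|=\exp\big(\pm2\pi y\,(m(\xi)-s_p+s_r)\big).
\]
The denominator in \eqref{eqn:sum} has size $e^{2\pi y\eta_r}$ on the first ray and size $1$ on the second. So for $r\ne p$ the upper bound in \eqref{eqn:window} makes the fraction decay exponentially on the first ray, and the lower bound does so on the second. The inequalities are strict. After shrinking $\varepsilon$, the decay therefore holds within angle $\varepsilon$ of both rays.

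Since $a(\xi)\ne0$, these two thin sectors avoid the rays through $\Pi$. By Theorem \ref{thm:convergence}(b), $f$ has the Gevrey expansion $\hy_p$ on both.

It remains to treat the region $|\arg z-\theta|\le\frac\pi2-\varepsilon$, $|w|\ge R_0$, with $R_0$ large. By Theorem \ref{thm:convergence}(c), the function $w^j(f-\sum_{k<j}y_{p,k}w^{-k})$ is holomorphic there and of exponential type. On the two sides it is at most $C^{j+1}j!$. On the arc $|w|=R_0$ it satisfies a bound of the same form, because $|y_{p,k}|\le C^{k+1}k!$. The opening is less than $\pi$, so the Phragm\'en--Lindel\"of principle gives this bound throughout.
\end{proof}

We now compute the Stokes matrix. For a basis $(E_p)$ of $K_T(X)$, put $f_p^+=e^{u_pw}\cZ(E_p)$. These vectors are independent for every $z$, by \eqref{eqn:pairing} and the perfectness of $\chi_T$. Define $f^-_p$ by
\[
\big(f^-_p(e^{\pi\ii}z),f_r^+(z)\big)=\delta_{pr}.
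\]
Write $\chi_T(E_p,E_r)=\sum_mg_{pr}^m\,t^m$, and set
\[
\omega_{pr}^m=u_r-u_p-2\pi\ii m,\qquad S_{pr}(w)=\sum_mg^m_{pr}\,e^{-\omega_{pr}^mw}.
\]
Then \eqref{eqn:pairing} is equivalent to each of
\begin{equation}\label{eqn:stokes}
f_p^+(z)=\sum_rS_{pr}(w)f^-_r(z),\qquad f_r^+(z)=\sum_pS_{pr}(-w)f_p^-(e^{2\pi\ii}z).
\end{equation}

Take $E_p=\Delta_p$. By \eqref{eqn:unitary} and \eqref{eqn:y} we have $(\hy_p(-z),\hy_r(z))=\delta_{pr}$. So $f^-_p$ is the Borel sum of $\hy_p$ in the direction $\theta+\pi$, and \eqref{eqn:stokes} says that the Stokes matrix is the Gram matrix. Together with Proposition \ref{prop:envelope}, this proves part (3) of the main theorem.

\begin{example}
Let $X=\bP^1$, with tangent weight $\lambda>0$ at $0$ and $-\lambda$ at $\infty$. Take $\tau$ and $\ell$ real and $\theta=0$. Then $s_\infty-s_0=\lambda/2$, so $\Delta_0=\cO$ and $\Delta_\infty=\cO_\infty$. With $t=e^{-2\pi\ii\lambda/z}$, the Gram matrix is
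\[
\begin{pmatrix}1&1\\-t^{-1}&1-t^{-1}\end{pmatrix}.
\]
The two central charges are Bessel functions of order $\lambda/z$, and the theorem recovers the summability of their Debye expansions.
\end{example}

\section{Analytic continuation}\label{sec:continuation}

In this section $T=\bC^*$. Let $\gamma$ be a path in $H$ starting in $\cU$. Suppose that along $\gamma$ the quantum product continues analytically and stays semisimple, and that $u_p-u_r\notin2\pi\ii\lambda\bZ$ for $p\ne r$. The $u_p$ are then local coordinates, and the flat sections $\cZ(V)$ and $e^{-u_p/z}\hy_p$ continue along $\gamma$. Fix a direction $\theta$ that is admissible at the end point.

\subsection{Mutations}
For a basis $(E_p)$ of $K_T(X)$, consider the following open condition on a point $u$ and a direction $\vartheta$:
\begin{equation}\label{eqn:order}
\Im(e^{-\ii\vartheta}\omega^m_{pr})>0\quad\text{for every nonzero term of }S-1 .
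\end{equation}
It holds for a periodic exceptional collection for the data \eqref{eqn:slope}. It makes the two transition matrices in \eqref{eqn:stokes} equal to $1+O(e^{-c|w|})$ near $\arg z=\vartheta+\frac\pi2$ and $\arg z=\vartheta-\frac\pi2$ respectively.

Call the basis \emph{bounded} at $(u,\vartheta)$ if $f^+$ and $f^-$ are bounded as $z\to0$, uniformly near $u$, on sectors of opening greater than $\pi$ about $\vartheta$ and $\vartheta+\pi$. The Ramis--Sibuya theorem \cite{Ba} says that bounded holomorphic functions on sectors covering a punctured disc have a common Gevrey expansion, provided their differences are $O(e^{-c|w|})$. So a bounded basis satisfying \eqref{eqn:order} gives Borel sums.

\begin{lemma}\label{lem:propagate}
On a connected open set of pairs $(u,\vartheta)$ where \eqref{eqn:order} holds, a basis that is bounded at one point is bounded at all points.
\end{lemma}
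\begin{proof}
Near any such pair there are holomorphic matrices $h^\pm$, defined for large $|w|$ on two fixed sectors of opening greater than $\pi$, that satisfy the relations \eqref{eqn:stokes}. They can be chosen bounded, with bounded inverses, and holomorphic in $u$. Indeed, a partition of unity trivializes the bundle glued by these relations, with Cauchy--Riemann operator $\bar\partial+O(e^{-c|w|})$. For large $|w|$, a Neumann series gives a holomorphic frame close to the identity.

The matrices $f^\pm(h^\pm)^{-1}$ glue to a single holomorphic function on a punctured neighbourhood of $w=\infty$. The basis is bounded exactly when its Laurent coefficients of positive degree in $w$ vanish near $u$. These coefficients are holomorphic in $u$, so the identity theorem applies.
\end{proof}

\begin{theorem}\label{thm:mutation}
At the end point of $\gamma$ there is a periodic exceptional collection $(E_p)$ for the data \eqref{eqn:slope} such that $e^{u_p/z}\cZ(E_p)$ is the Borel sum of $\hy_p$ in the direction $\theta$. It is obtained from the stable envelopes by finitely many periodic mutations. The Stokes matrix is its Gram matrix.
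\end{theorem}
\begin{proof}
The walls $s_r-s_p\in M(\xi)$ are locally finite. After a perturbation, $\gamma$ starts off the walls and crosses them transversally, one at a time. Theorem \ref{thm:main} gives a bounded collection at the start. Lemma \ref{lem:propagate} keeps it bounded between walls. Its expansion is holomorphic in $u$, so it remains $\hy_p$.

Suppose that at the point $u^0$ the object $E_p\otimes m$ overtakes its successor $E_r$. Put $x=\omega^m_{pr}$ and $g=g^m_{pr}$. At $u^0$ the number $e^{-\ii\theta}x$ is real and nonzero. Assume it is positive.

Replace $E_p\otimes m$ by its right mutation through $E_r$, and do the same for all twists of this pair. These pairs are adjacent and disjoint. We get a periodic exceptional collection $(E'_j)$ for the slope beyond the wall, with
\[
f'^+_p=f_p^+-g\,e^{-xw}f_r^+,\qquad f'^+_j=f^+_j\quad(j\ne p).
\]

Fix a small $\varepsilon>0$. At $u^0$, the old basis satisfies \eqref{eqn:order} for $\theta-\varepsilon$, and the new basis satisfies it for $\theta+\varepsilon$. By Lemma \ref{lem:propagate}, the old basis is bounded at $(u^0,\theta-\varepsilon)$. For $u$ near $u^0$, the last display then shows that the matrix $f'^+$ and its inverse are bounded on
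\[
\theta-\tfrac\pi2+\tfrac\varepsilon2\le\arg z\le\theta+\tfrac\pi2-\varepsilon .
\]

On $\theta+\frac\pi2-\varepsilon\le\arg z\le\theta+\frac\pi2+2\varepsilon$, express $f'^+$ through the old $f^-$. By \eqref{eqn:pairing}, the coefficients are formed as in \eqref{eqn:stokes} from $\chi_T(E'_j,E_k)$. The off-diagonal terms between the two tied objects vanish, because the invariant parts of
\[
\chi_T([E_p\otimes m]-g[E_r],[E_r])\qquad\text{and}\qquad\chi_T(E_r,E_p\otimes m)
\]
are zero. So for small $\varepsilon$ the coefficient matrix is $1+O(e^{-c|w|})$. Thus $f'^+$ and its inverse are bounded on this sector as well.

The new basis is therefore bounded at $(u^0,\theta+\varepsilon)$. By Lemma \ref{lem:propagate}, it is bounded beyond the wall in the direction $\theta$. The expansion is unchanged, since $e^{-xw}$ decays on $\arg z=\theta$.

If $e^{-\ii\theta}x<0$, use the left mutation of $E_r$ through $E_p\otimes m$, and exchange the roles of the two relations in \eqref{eqn:stokes}. The last assertion follows from \eqref{eqn:stokes} as before.
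\end{proof}

\subsection{The Borel plane}

\begin{theorem}\label{thm:resurgence}
At the end point of $\gamma$, the Borel transform $\sum_ky_{p,k}(x-u_p)^k/k!$ continues analytically along every path that starts near $u_p$ and avoids $\Sigma=\bigcup_r(u_r+2\pi\ii\lambda\bZ)$.
\end{theorem}
\begin{proof}
Take $(E_p)$ as in Theorem \ref{thm:mutation}. For $x_0\in u_r+2\pi\ii\lambda\bZ$ let
\[
I^\pm_{x_0}(x)=\int f_r^\pm\,e^{(x-x_0)w}\,\frac{dw}w .
\]
The path runs from a fixed point to infinity, along a ray on which the exponential decays. The ray lies in $|\arg z-\theta|\le\frac\pi2$ for $f^+$, and in the opposite half-plane for $f^-$. Rotating the ray shows that $I^\pm_{x_0}$ is holomorphic off the cut $x_0\pm e^{\ii\theta}\bR_{\ge0}$.

The lines $x_0+e^{\ii\theta}\bR$, for $x_0\in\Sigma$, are distinct and locally finite. They divide the plane into strips. On a given strip, $I^\pm_{x_0}$ can be computed along one of the two rays $\arg z=\theta\pm\frac\pi2$. By \eqref{eqn:stokes} and \eqref{eqn:order}, each $I^+_{x_0}$ is then a finite integer combination of the functions $I^-$, up to an entire function. The converse also holds, because the inverse Gram matrix has entries in $\bZ[M]$ and is again unitriangular in the sense of \eqref{eqn:order}.

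So on each strip the two families span the same space modulo entire functions. To cross the line through $x_0$, use the family $I^+$ on the side of $x_0$ away from the cut of $I^+_{x_0}$, and the family $I^-$ on the other side. Hence every function in this space continues along every path in $\bC\setminus\Sigma$.

By Laplace inversion, the Borel transform of $\hy_p$ is $\frac1{2\pi\ii}$ times the jump of $I^+_{u_p}$ across its cut. It is thus the difference of two such functions.
\end{proof}

Theorems \ref{thm:mutation} and \ref{thm:resurgence} prove part (4) of the main theorem.

\end{document}
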